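# Equilibrium states of smooth maps: spectral gap and limit theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the transfer operator of a $C^\infty$ self-map of a closed manifold, with a Hölder weight, has a spectral gap as soon as the pressure is not carried by discs of dimension smaller than the unstable dimension of the equilibrium states. The dimension is arbitrary, the map may have critical points, and no dominated splitting is assumed.

It follows that there are finitely many ergodic equilibrium states. Each of them is, up to a period, exponentially mixing of all orders and satisfies the almost sure invariance principle. In particular, entropy-hyperbolic $C^\infty$ diffeomorphisms have finitely many ergodic measures of maximal entropy in every dimension, as conjectured by Buzzi. The proof uses no symbolic coding.

**Notation.** Throughout, $M\subset\mathbb R^\ell$ is a compact connected $C^\infty$ manifold of dimension $k$ without boundary, with the Euclidean distance, and $f\colon M\to M$ is a $C^\infty$ map. We extend $f$ near $M$ by composing with the nearest point projection. This only adds Lyapunov exponents equal to $-\infty$. We fix $\Lambda\ge1$ such that $f$ is $e^\Lambda$-Lipschitz and $\|Df\|\le e^\Lambda$ on $M$.

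Compositions are written by juxtaposition. For a map $\sigma$ on a cube, set $\|\sigma\|_r:=\max_{1\le i\le r}\sup\|D^i\sigma\|$. A *$j$-disc* is a $C^r$ map $[0,1]^j\to M$, not necessarily injective or immersive. To *subdivide* a map is to cut its cube into equal subcubes and precompose with their affine parametrizations. The integer $u$ is fixed in the Introduction. We set $Q:=[0,1]^u$ and $J\sigma:=\partial_1\sigma\wedge\dots\wedge\partial_u\sigma$.

For a function $\phi$ on $M$, set $S_n\phi:=\sum_{i<n}\phi\circ f^i$ and $\Omega(\phi):=\max\phi-\min\phi$. Points $x,y$ are $(n,\epsilon)$-separated if $|f^i(x)-f^i(y)|>\epsilon$ for some $0\le i\le n$. For $A\subset M$,
$$Z_n(A,\epsilon):=\sup\Big\{\sum_{x\in E}e^{S_n\phi(x)}:\ E\subset A\text{ is }(n,\epsilon)\text{-separated}\Big\}.$$
The sign $\lesssim$ denotes an inequality up to a constant independent of the time and of the disc.

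## 1. Introduction and results

Let $\phi\colon M\to\mathbb R$ be a $\gamma$-Hölder weight, with $0<\gamma\le1$. Its *pressure* is
$$P(\phi):=\sup\{\mathrm{Ent}_f(\nu)+\langle\nu,\phi\rangle\},$$
where $\nu$ runs over the invariant probability measures. A measure attaining the supremum is an *equilibrium state*. Such measures exist because the entropy of a $C^\infty$ map is upper semi-continuous [New89].

For a generic holomorphic endomorphism of $\mathbb P^k$ of degree $d$, Bianchi and Dinh [BD24] proved that the transfer operator has a spectral gap when $\Omega(\phi)<\log d$, and deduced the limit theorems for the equilibrium state. These maps are not uniformly hyperbolic and may have critical points on their Julia set. The threshold $\log d$ is the difference between the entropy of the map and the entropy that a hypersurface can carry. Pluripotential theory turns this difference into a contraction.

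We show that such a gap between dimensions is enough by itself. It needs no complex structure, and it applies to saddle dynamics as well as to expanding dynamics.

Define the pressure carried by $j$-discs as
$$P_j(\phi):=\lim_{r\to\infty}\lim_{\epsilon\to0}\limsup_{n\to\infty}\frac1n\log\sup_{\|\sigma\|_r\le1}Z_n\big(\sigma([0,1]^j),\epsilon\big).$$
Thus $P_0(\phi)=\max_\nu\langle\nu,\phi\rangle$ and $P_k(\phi)=P(\phi)$. The numbers $H_j(f):=P_j(0)$ are Buzzi's uniform dimensional entropies [Buz09]. We assume that, for some $1\le u\le k$:

**(A1)** $P_{u-1}(\phi)<P(\phi)$;

**(A2)** every ergodic equilibrium state of $\phi$ has at most $u$ non-negative Lyapunov exponents, counted with multiplicity.

A *$u$-density* is a function $\rho\colon M\times\bigwedge^u\mathbb R^\ell\to\mathbb C$ with $\rho(x,t\xi)=|t|\rho(x,\xi)$ for real $t$. Let $\mathcal D$ be the space of those which are $\gamma$-Hölder on bounded sets. The *transfer operator* is
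$$\mathcal L_\phi\rho(x,\xi):=e^{\phi(x)}\rho\big(f(x),\textstyle\bigwedge^uDf(x)\,\xi\big).$$
For $u=k$, the area formula shows that it is the adjoint of $g\mapsto\sum_{f(x)=y}e^{\phi(x)}g(x)$, the operator studied in [BD24].

**Theorem 1.1.** *Assume* (A1) *and* (A2). *There is a Banach space $\mathcal B$, obtained by completing $\mathcal D$ for an explicit semi-norm, on which $\mathcal L_\phi$ and the multiplications by $\gamma$-Hölder functions are bounded. The spectral radius of $\mathcal L_\phi$ on $\mathcal B$ is $e^{P(\phi)}$, and its essential spectral radius is strictly smaller.*

**Theorem 1.2.** *Assume* (A1) *and* (A2). *Then $\phi$ has finitely many ergodic equilibrium states. Each of them is the average of finitely many measures, say $q$, which are cyclically permuted by $f$. If $\nu$ is one of these measures and $F:=f^q$, the following properties hold.*

1. *There are $\vartheta<1$ and constants $C_l$ such that, for all $\gamma$-Hölder functions $g_0,\dots,g_l$ and all $0=n_0\le\dots\le n_l$,*
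$$\Big|\Big\langle\nu,\prod_ig_i\circ F^{n_i}\Big\rangle-\prod_i\langle\nu,g_i\rangle\Big|\le C_l\,\vartheta^{\min(n_{i+1}-n_i)}\prod_i\|g_i\|_{C^\gamma}.$$
2. *Every Hölder observable satisfies the almost sure invariance principle for $(F,\nu)$, with error $o(n^{1/4+\epsilon})$ for all $\epsilon>0$. So it satisfies the central limit theorem and, if its variance is not zero, the law of the iterated logarithm.*

*Moreover, if $\psi$ is Hölder and $\phi+t\psi$ satisfies* (A1) *and* (A2) *for all $t$ in an open interval, then $t\mapsto P(\phi+t\psi)$ is real analytic outside a discrete subset of this interval.*

Neither assumption can be dropped. The product of an Anosov map of $\mathbb T^2$ with the identity of the circle has infinitely many ergodic measures of maximal entropy. With $\phi=0$, it satisfies (A1) for $u=1$ and (A2) for $u=2$.

**Corollary 1.3.** *Let $h$ be the topological entropy of $f$. Theorems 1.1 and 1.2 apply in each of the following cases.*

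(a) *$f$ is a diffeomorphism and, for some $1\le u\le k-1$,*
$$\Omega(\phi)<h-\max\{H_{u-1}(f),\,H_{k-u-1}(f^{-1})\}.$$

(b) *$\Omega(\phi)<h-H_{k-1}(f)$.*

(c) *$M$ is a surface, every point has at most $d$ preimages, and $P(\phi)>\log d+\max_\nu\langle\nu,\phi\rangle$.*

(d) *$f$ is the restriction to $\mathbb P^k(\mathbb R)$ of a real endomorphism of $\mathbb P^k$ of degree $d\ge2$, and $\Omega(\phi)<h-(k-1)\log d$.*

The maps for which the right-hand side is positive in (a), respectively (b), are called *entropy-hyperbolic*, respectively *entropy-expanding* [Buz09]. Buzzi proved that entropy-expanding maps have finitely many ergodic measures of maximal entropy, and conjectured the same for entropy-hyperbolic diffeomorphisms.

For surface diffeomorphisms, finiteness is the theorem of Buzzi–Crovisier–Sarig [BCS22]. The same authors proved exponential mixing and limit theorems in [BCS25], through a strongly positively recurrent coding. Luo–Yang [LY26] treated the weights with $\Omega(\phi)<h$ on surfaces. In higher dimension, [BCS25] gives a criterion and verifies it on examples with dominated splittings. For maps with critical points, Li [Li26] obtained uniqueness results under partial hyperbolicity. The coding of [ALP24] applies to the measures which integrate the logarithm of the distance to the critical set, a restriction that we do not need.

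We do not claim uniqueness, which fails for instance for two disjoint horseshoes of equal entropy. Note also that (A1) concerns real discs. For $z\mapsto z^d$ the unit circle carries all the entropy, so our results do not contain those of [BD24].

There are three difficulties. First, without invariant cones there is no class of admissible unstable discs. We use all $C^r$ discs, including degenerate ones. Near its degenerate points a disc is close to a few discs of lower dimension, so (A1) makes such points rare. This gives hyperbolicity along most orbits.

Second, two nearby discs must be matched so that their images come closer. We do so with one reparametrization of the whole disc, which leaves no unmatched piece.

Third, the leading eigenvalue may have Jordan blocks. We recover the equilibrium states from a trace, which is shown to dominate all of them.

Norms defined by integrating on discs and comparing nearby discs come from Gouëzel–Liverani [GL08] and Demers–Liverani [DL08]. The partitions are those of Yomdin and Gromov [Yom87, Gro87], and Lemma 2.4 is a variant of Yomdin's quantitative Sard theorem [Yom83]. Counting the orbits that meet lower-dimensional discs is Buzzi's idea. Iterated reparametrizations with geometric control were developed by Burguet [Bur24] for curves and by Ben Ovadia–Burguet [BOB25] for discs.

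**Outline of the organization of the paper.** Section 2 constructs the partitions of discs. Section 3 shows that non-hyperbolic orbit segments have small weight. Theorem 1.1 is proved in Section 4, and Theorem 1.2 and Corollary 1.3 in Section 5.

## 2. Preliminaries and partitions of discs

From now on we write $P:=P(\phi)$ and $c_0:=P-P_{u-1}(\phi)>0$.

### 2.1. Two classical tools

We use the Yomdin–Gromov lemma [Gro87] in the following form. The last assertion is part of the uniform parametrization theorem of [KPV19].

**Lemma 2.1.** *Let $(X_t)$ be a semi-algebraic family of closed subsets of a fixed cube, of dimension at most $j$, and let $r\ge1$. There is $C$ such that each $X_t$ is the union of the images of at most $C$ maps $[0,1]^j\to X_t$ with $\|\cdot\|_r\le C$. If $X_t$ has pure dimension $j$, these maps can be chosen injective on the open cube, with disjoint images of the open cube.*

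**Lemma 2.2.** *If an ergodic measure $\nu$ has at most $u$ non-negative exponents, then $P_u(\psi)\ge\mathrm{Ent}_f(\nu)+\langle\nu,\psi\rangle$ for every continuous $\psi$.*

*Proof.* By the stable manifold theorem for non-invertible maps [RS80], almost every $x$ has a local stable manifold $W_x$ of codimension $j\le u$. By Lusin's theorem, on a set $X$ of positive measure these manifolds have uniform size and contraction, and vary continuously in the $C^1$ topology. After shrinking $X$, a smooth $j$-disc meets each $W_x$ at some point $y(x)$.

Fix $\eta>0$. The Brin–Katok and Birkhoff theorems give $\epsilon>0$ and, for large $n$, $(n,3\epsilon)$-separated subsets of $X$ with at least $e^{n(\mathrm{Ent}_f(\nu)-\eta)}$ points, on which $S_n\psi\ge n(\langle\nu,\psi\rangle-\eta)$. The orbits of $x$ and $y(x)$ are $\epsilon$-close after a fixed time. So a proportion, bounded from below, of the points $y(x)$ are $(n,\epsilon)$-separated. Since $S_n\psi(y(x))-S_n\psi(x)=o(n)$, the lemma follows. ∎

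### 2.2. Partitions

The next statement does not use (A1) or (A2).

**Proposition 2.3.** *Let $\eta>0$. For every large $r$ there are $K\in\mathbb N$ and $0<\epsilon<1$ with the following property. Let $\mathcal W$ be the set of $u$-discs with $\|\sigma\|_r\le\epsilon$. To each $\sigma\in\mathcal W$ and each positive multiple $n$ of $K$ we can attach a finite family $\mathcal P_n(\sigma)$ of $C^r$ maps $\theta\colon Q\to Q$, called pieces, such that:*

(i) *The pieces are injective on the interior of $Q$, and their images cover $Q$ and overlap in null sets. Moreover,*
$$\mathcal P_{n+m}(\sigma)=\{\theta\theta':\ \theta\in\mathcal P_n(\sigma),\ \theta'\in\mathcal P_m(f^n\sigma\theta)\}.$$

(ii) *We have $\|\theta\|_2\le\frac12$ and $\|f^n\sigma\theta\|_r\le\epsilon/2$. The map $f^i\sigma\theta$ is $2^{-(n-i)/K}$-Lipschitz for $0\le i\le n$. For fixed $n$, the number of pieces and their $C^r$ norms are bounded independently of $\sigma$.*

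(iii) *Set $w(\theta):=\max e^{(S_n\phi)\sigma\theta}$. For $A\subset Q$, let $w_n(A)$ be the sum of $w(\theta)$ over the pieces whose image meets $A$. Then, for every $\epsilon'>0$,*
$$w_n(A)\lesssim e^{\eta n}Z_n(\sigma(A),\epsilon)\qquad\text{and}\qquad Z_n(\sigma(A),\epsilon')\le C(\epsilon')\,w_n(A).$$

*Proof.* In this proof $C_r$ denotes constants independent of $K$ and $\epsilon$. If $\epsilon\le e^{-\Lambda K}$ is small enough in terms of $K$ and $r$, the chain rule gives $\|f^K\sigma\|_r\le2e^{\Lambda K}\epsilon$ on $\mathcal W$. Subdivide $Q$ into at most $C_re^{u\Lambda K/r}$ cubes so that, for each affine parametrization $a$, the map $G:=\epsilon^{-1}f^K\sigma a$ satisfies $\|D^rG\|\le1$. Let $p$ be a Taylor polynomial of $G$ of degree $r-1$. The derivatives of $G-p$ of order $0$ to $r$ are bounded by $C_r$.

For each half-open unit cube $\mathcal C$ of the lattice $\mathbb Z^\ell$, apply Lemma 2.1 to the closure of the graph of $p$ over the interior of $Q\cap p^{-1}(\mathcal C)$. We get at most $C_r$ maps $\theta$ with $\|\theta\|_r\le C_r$ and $\|p\theta\|_r\le C_r$, hence $\|G\theta\|_r\le C_r$. After a further bounded subdivision, $\|a\theta\|_r\le\frac12$ and $\|G\theta\|_r\le\frac12$. The maps $a\theta$ form $\mathcal P_K(\sigma)$.

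The set $G\theta(Q)$ lies within $C_r$ of $\mathcal C$. So a ball of radius $\epsilon$ meets the image of $f^K\sigma\theta$ for at most $C_re^{u\Lambda K/r}$ pieces $\theta\in\mathcal P_K(\sigma)$. Choosing $r$ and then $K$ large, this number is at most $e^{\eta K/2}$.

Define $\mathcal P_n$ by the recursion in (i). Property (ii) follows from the chain rule. Summing a geometric series, it implies that for every real $\gamma$-Hölder function $\psi$,
$$\|e^{(S_n\psi)\sigma\theta}\|_{C^\gamma}\lesssim\min e^{(S_n\psi)\sigma\theta}.\tag{2.1}$$

Take a maximal $(n,\epsilon)$-separated set $E\subset\sigma(A)$. Every piece meeting $A$ contains a point $z$ such that the orbit of $\sigma(z)$ is $\epsilon$-close to that of some $x\in E$ up to time $n$. By the local count above, each $x$ corresponds to at most $e^{\eta n/2}$ pieces. For $\epsilon$ small, their weights are $\lesssim e^{S_n\phi(x)+\eta n/2}$. This gives the first inequality in (iii). The second holds because, by (ii), a set $\sigma\theta(Q)$ contains at most $C(\epsilon')$ points which are $(n,\epsilon')$-separated. ∎

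The weights are submultiplicative: $w(\theta\theta')\le w(\theta)w(\theta')$. By (iii), for large $n$,
$$w_n(Q)\le e^{n(P+2\eta)}.\tag{2.2}$$
By (iii) and the definition of $P_{u-1}$, the following also holds for $r$ and $n$ large. If $\sigma(A)$ lies within distance $e^{-3\Lambda n/2}$ of a union of $R$ discs of dimension $u-1$ with $\|\cdot\|_r\le1$, then
$$w_n(A)\le R\,e^{n(P-c_0+3\eta)}.\tag{2.3}$$

### 2.3. Degenerate points

**Lemma 2.4.** *Let $\sigma$ be a $u$-disc with $\|\sigma\|_r\le1$, $r\ge2$, and let $\delta>0$ be small. The image of $\{|J\sigma|\le\delta\}$ lies within distance $C\delta^{1/u}$ of a union of at most $C\delta^{-u/r}$ discs of dimension $u-1$ with $\|\cdot\|_r\le1$. The constant $C$ does not depend on $\sigma$ or $\delta$.*

*Proof.* After subdividing into $O(\delta^{-u/r})$ cubes, we can assume that $\sigma$ is within $O(\delta)$, in the $C^1$ norm, of a polynomial map $p$ of degree less than $r$. The set considered is then contained in $A:=\{z\in Q:|Jp(z)|\le C\delta\}$.

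For each coordinate projection $\pi_I\colon\mathbb R^\ell\to\mathbb R^u$, let $A_I\subset A$ be the set where the minor $\det D(\pi_Ip)$ is non-zero and has the largest modulus among all minors. Set
$$Y:=p\big(Q\cap\{Jp=0\}\big)\cup\bigcup_Ip(\partial A_I).$$
This set has dimension at most $u-1$, by the semi-algebraic Sard theorem. It belongs to a fixed semi-algebraic family.

Let $z$ be in the interior $U$ of $A_I$. On $U$ the map $\pi_Ip$ is a local diffeomorphism, and $|Dp\cdot v|\lesssim|D(\pi_Ip)\cdot v|$ by Cramer's rule. The set $\pi_Ip(U)$ has volume $O(\delta)$. So some segment of length $O(\delta^{1/u})$ issued from $\pi_Ip(z)$ does not lift entirely to $U$. Its maximal lift from $z$ accumulates on $\partial A_I$. Hence $p(z)$ is within $O(\delta^{1/u})$ of $Y$.

The other points of $A$ are mapped into $Y$. It remains to parametrize $Y$ by Lemma 2.1, project to $M$, and subdivide. ∎

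Set $\delta_m:=e^{-2u\Lambda m}$. Suppose that $\eta\le c_0/10$ and that $r$ is large. Lemma 2.4 and (2.3) give, for every large multiple $m$ of $K$ and every $\sigma\in\mathcal W$,
$$w_m\big(\{|J\sigma|\le\delta_m\}\big)\le e^{m(P-c_0/2)}.\tag{2.4}$$

## 3. Hyperbolicity along most orbits

Consider sets $A_n(\sigma)\subset Q$ indexed by $n$ and by the $u$-discs with $\|\sigma\|_r\le1$. We call this family *$(r,c)$-negligible* if, for every $\epsilon>0$ and all large $n$,
$$\sup_\sigma Z_n\big(\sigma(A_n(\sigma)),\epsilon\big)\le e^{n(P-c)}.$$
This notion does not refer to a partition, and it persists when $r$ increases. This will allow us to fix the constants of this section before choosing the Banach space.

### 3.1. The tangent directions

A time $t$ is *$C$-regular* for a point $z$ of a disc $\sigma$ if, for all $v\in\mathbb R^u$ and $0\le j\le t$,
$$C\,|D(f^t\sigma)(z)v|\ge\max\{|v|,\ |D(f^j\sigma)(z)v|\}.$$

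**Proposition 3.1.** *For every $0<\zeta<1$ there are $r,c,C>0$ such that the points for which more than $\zeta n$ times in $[0,n]$ are not $C$-regular form an $(r,c)$-negligible family.*

*Proof.* Use Proposition 2.3 with $\eta=\zeta c_0/60$. Fix a multiple $m$ of $K$ satisfying (2.2), (2.4) and $\log2\le\eta m$. After a bounded subdivision we can assume that $\sigma\in\mathcal W$.

Given $z$, set $(\sigma_0,z_0):=(\sigma,z)$. Choose inductively $\theta_i\in\mathcal P_m(\sigma_i)$ and $z_{i+1}$ with $\theta_i(z_{i+1})=z_i$, and set $\sigma_{i+1}:=f^m\sigma_i\theta_i$. Call the index $i$ *degenerate* if $|J\sigma_i(z_i)|\le\delta_m$.

Suppose that $i$ is not degenerate, and let $\theta:=\theta_0\cdots\theta_{i-1}$. Since $\|D\sigma_i\|\le1$, we have $|D\sigma_i(z_i)v'|\ge\delta_m|v'|$ for all $v'$. In particular $D\theta(z_i)$ is invertible. The maps $\theta$ and $f^j\sigma\theta$, for $j\le im$, are $1$-Lipschitz. Writing $v=D\theta(z_i)v'$, we see that the time $im$ is $\delta_m^{-1}$-regular. Hence all non-negative times in $(im-m,im]$ are $C$-regular, with $C:=e^{\Lambda m}/\delta_m$.

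Let $l:=\lceil n/m\rceil+1$. If more than $\zeta n$ times in $[0,n]$ are not regular and $n$ is large, at least $\zeta l/2$ indices $i<l$ are degenerate. There are at most $2^l$ choices for the set of degenerate indices. Use (2.4) at these indices and (2.2) at the others. The corresponding pieces of $\mathcal P_{lm}(\sigma)$ have total weight at most
$$2^le^{lm(P+2\eta)}e^{-\zeta lmc_0/4}\le e^{lm(P-\zeta c_0/5)}.$$
By Proposition 2.3(iii), we can take $c=\zeta c_0/6$. ∎

### 3.2. The transverse directions

For $\chi>0$, let $B_n^\chi(\sigma)$ be the set of $z$ at which $D(f^n\sigma)$ has rank $u$ and, for some $v\in\mathbb R^\ell$,
$$\mathrm{dist}\big(Df^n(\sigma(z))v,\ \mathrm{Im}\,D(f^n\sigma)(z)\big)>e^{-\chi n}|v|.$$

**Proposition 3.2.** *There are $\chi,r,c>0$ such that the family $B_n^\chi(\sigma)$ is $(r,c)$-negligible.*

*Proof.* Let $\widehat M$ be the compact space of sequences $\hat x=(x_j,E_j)_{j\ge0}$, where $x_{j+1}=f(x_j)$ and the $E_j$ are $u$-planes of $\mathbb R^\ell$ with $Df(x_j)E_j\subset E_{j+1}$. The shift acts on it continuously.

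Let $a_l(\hat x)$ be the logarithm of the norm of $Df^l(x_0)\colon\mathbb R^\ell/E_0\to\mathbb R^\ell/E_l$. This is a subadditive cocycle with $a_l\le\Lambda l$, and $\max(a_l,-T)$ is continuous for each $T$. Define also the closed sets
$$R(C,l):=\{\hat x:\ C|Df^l(x_0)v|\ge|v|\text{ for all }v\in E_0\}.$$

To $z\in B_n^\chi(\sigma)$ attach a sequence $\hat x$ with $x_0=\sigma(z)$ and $E_j=\mathrm{Im}\,D(f^j\sigma)(z)$ for $j\le n$. Then $a_n(\hat x)>-\chi n$. If a time $t\in[l,n]$ is $C$-regular, the shift of $\hat x$ by $t-l$ belongs to $R(C,l)$.

Suppose that the statement fails, and take $\chi=c=1/i$ and $r=i$. There are $\epsilon_i>0$ and, for infinitely many $n$, a disc $\sigma$ and points of $B_n^{1/i}(\sigma)$ whose images are $(n,\epsilon_i)$-separated, with total weight larger than $e^{n(P-1/i)}$.

Let $r_q,c_q,C_q$ be given by Proposition 3.1 for $\zeta=1/q$, $q\ge2$. Let $I_i$ be the set of $q\le i$ with $r_q\le i$ and $c_q>1/i$. Each $q$ belongs to $I_i$ for $i$ large. For large $n$ we keep half of the weight after discarding the points which, for some $q\in I_i$, have more than $n/q$ times that are not $C_q$-regular.

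Average the empirical measures of length $n$ of the remaining sequences, with weights proportional to $e^{S_n\phi(x_0)}$. Let $\hat\nu_i$ be a limit as $n\to\infty$, and $\nu_i$ its projection to $M$. The proof of the variational principle [Wal82, Theorem 9.10] gives
$$\mathrm{Ent}_f(\nu_i)+\langle\nu_i,\phi\rangle\ge P-1/i.$$
By subadditivity and by construction, for all $l$, $T$ and $q\in I_i$,
$$\langle\hat\nu_i,\max(a_l,-T)\rangle\ge-l/i\qquad\text{and}\qquad\hat\nu_i(R(C_q,l))\ge1-1/q.$$

Let $\hat\nu$ be a limit of the $\hat\nu_i$. By upper semi-continuity of the entropy, its projection is an equilibrium state. Moreover, $\langle\hat\nu,a_l\rangle\ge0$ and $\hat\nu(R(C_q,l))\ge1-1/q$ for all $l$ and $q$. So almost every $\hat x$ belongs, for some $C$, to $R(C,l)$ for infinitely many $l$.

Let $V(x_0)$ be the Oseledets space of vectors with negative exponent. What precedes shows that $V(x_0)\cap E_0=\{0\}$ almost everywhere. By (A2), $V(x_0)$ has codimension at most $u$. Hence $\mathbb R^\ell=E_0\oplus V(x_0)$, and $\lim a_l/l<0$ almost everywhere. By Kingman's theorem, this contradicts $\langle\hat\nu,a_l\rangle\ge0$. ∎

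## 4. Spectral gap for the transfer operator

### 4.1. The norms

We choose the constants in the following order.

- Take $\chi\le\Lambda$ and a constant $c_1$ from Proposition 3.2.
- Set $\zeta:=\chi/(8\Lambda)$, and take a constant $c_2$ from Proposition 3.1.
- Set $c:=\frac14\min(c_0,c_1,c_2)$, $\ \alpha:=\gamma/2$ and $\beta:=\min\big(\gamma/4,\,c/(16\Lambda)\big)$.
- Set $\eta:=\min\big(c/4,\,\beta\chi/12,\,\gamma c_0/100\big)$.
- Take $r\ge\max(2,8u\Lambda/\eta)$ so large that all the statements of Sections 2 and 3 apply with these constants.

Proposition 2.3 then fixes $K$, $\epsilon$ and $\mathcal W$.

For a $u$-disc $\sigma$, a function $g\in C^\gamma(Q)$ and $\rho\in\mathcal D$, set
$$\langle\sigma,g;\rho\rangle:=\int_Qg\,\rho(\sigma,J\sigma)\,dz.$$
This pairing is invariant under changes of variable. So, for $\sigma\in\mathcal W$ and $n$ a multiple of $K$,
$$\langle\sigma,g;\mathcal L_\psi^n\rho\rangle=\sum_{\theta\in\mathcal P_n(\sigma)}\big\langle f^n\sigma\theta,\ (g\,e^{(S_n\psi)\sigma})\theta;\ \rho\big\rangle.\tag{4.1}$$

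**Definition 4.1.** With suprema over $\sigma\ne\sigma'$ in $\mathcal W$ and $g\in C^\gamma(Q)$, set
$$|\rho|_0:=\sup_{\|g\|_{C^\gamma}\le1}|\langle\sigma,g;\rho\rangle|,\qquad|\rho|_1:=\sup_{\|g\|_{C^\alpha}\le1}|\langle\sigma,g;\rho\rangle|,$$
$$|\rho|_2:=\sup_{\|g\|_{C^\gamma}\le1}\frac{|\langle\sigma,g;\rho\rangle-\langle\sigma',g;\rho\rangle|}{\|\sigma-\sigma'\|_\infty^\beta},\qquad\|\rho\|:=|\rho|_1+|\rho|_2.$$

These quantities are finite on $\mathcal D$, because $\|\sigma-\sigma'\|_{C^1}\lesssim\|\sigma-\sigma'\|_\infty^{1/2}$ on $\mathcal W$. We let $\mathcal B$ be the closure of the image of $\mathcal D$ in the Banach space of functions of $(\sigma,g)$ which are linear in $g$ and have finite norm. Thus the pairings separate the points of $\mathcal B$.

**Lemma 4.2.** *Multiplication by $\psi\in C^\gamma(M,\mathbb C)$ has norm $\lesssim\|\psi\|_{C^\gamma}$ on $\mathcal B$. The operators $\mathcal L_\psi$ are bounded and depend analytically on $\psi$. The unit ball of $\mathcal B$ is totally bounded for $|\cdot|_0$.*

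*Proof.* We have the interpolation inequality
$$\|g\|_{C^\alpha}\lesssim\|g\|_\infty^{1/2}\|g\|_{C^\gamma}^{1/2}.\tag{4.2}$$
It gives $\|\psi\sigma-\psi\sigma'\|_{C^\alpha}\lesssim\|\psi\|_{C^\gamma}\|\sigma-\sigma'\|_\infty^{\gamma/2}$, and the first assertion follows.

A fixed subdivision of $Q$ turns every $f\sigma$, with $\sigma\in\mathcal W$, into discs of $\mathcal W$. So $\mathcal L_0$ is bounded, and $\mathcal L_\psi=e^\psi\mathcal L_0$.

Finally, the set $\mathcal W\times\{\|g\|_{C^\gamma}\le1\}$ is totally bounded for the distance $\|\sigma-\sigma'\|_\infty+\|g-g'\|_{C^\alpha}$. The unit ball of $\mathcal B$ is bounded and equicontinuous on it. The Arzelà–Ascoli theorem concludes. ∎

### 4.2. The main estimate

**Proposition 4.3.** *There is $\kappa<e^P$ such that, for every large multiple $N$ of $K$ and all $\rho\in\mathcal B$,*
$$\|\mathcal L_\phi^N\rho\|\le\kappa^N\|\rho\|+C_N|\rho|_0.$$

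*Proof.* It is enough to consider $\rho\in\mathcal D$. By (4.1) and (2.1), $|\mathcal L_\phi^N\rho|_0\le C_N|\rho|_0$.

**Step 1: the semi-norm $|\cdot|_1$.** Let $\sigma\in\mathcal W$ and $\|g\|_{C^\alpha}\le1$. In (4.1), write $g\theta$ as the constant $g(\theta(0))$ plus a function of $C^\alpha$ norm $\lesssim\|D\theta\|_\infty^\alpha$. By (2.1),
$$|\langle\sigma,g;\mathcal L_\phi^N\rho\rangle|\lesssim w_N(Q)\,|\rho|_0+\sum_\theta w(\theta)\|D\theta\|_\infty^\alpha\,|\rho|_1.$$

Consider the grid formed by the hyperplanes $z_i\in e^{-c_0N/4}\mathbb Z$. By (2.3), the pieces which meet it have total weight at most $e^{N(P-c_0/4)}$. The image of any other piece is connected, so it has diameter $\lesssim e^{-c_0N/4}$. Since $\|\theta\|_2\le\frac12$, interpolation gives $\|D\theta\|_\infty\lesssim e^{-c_0N/8}$ for such a piece. Hence
$$|\mathcal L_\phi^N\rho|_1\lesssim\big(e^{N(P-c_0/4)}+e^{N(P+2\eta-\gamma c_0/16)}\big)|\rho|_1+C_N|\rho|_0.\tag{4.3}$$

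For the semi-norm $|\cdot|_2$, take $\sigma,\sigma'\in\mathcal W$ and $\|g\|_{C^\gamma}\le1$, and set $\delta:=\|\sigma-\sigma'\|_\infty$. If $\delta$ is bounded from below in terms of $N$, the quotient defining $|\mathcal L_\phi^N\rho|_2$ is at most $C_N|\rho|_0$. So we fix $N$ and let $\delta\to0$. The terms $o(\cdot)$ below are uniform in $\sigma,\sigma',g$. By interpolation, $\|\sigma-\sigma'\|_{C^{r-1}}=o(1)$.

**Step 2: good and bad points.** Choose a multiple $n$ of $K$ with $\zeta N\le N-n\le2\zeta N$. Call $z\in Q$ *bad* in any of the following cases:

- $\mathrm{dist}(z,\partial Q)<e^{-2\Lambda N}$;
- more than $\zeta N$ times in $[0,N]$ are not regular for $z$, with the constant of Proposition 3.1;
- $z\in B_n^\chi(\sigma)$.

For the first case use (2.3), and for the second Proposition 3.1. For the third, use Proposition 3.2 up to time $n\ge3N/4$ and (2.2) afterwards. By the choice of $c$ and $\eta$, the pieces of $\mathcal P_N(\sigma)$ containing a bad point have total weight at most $e^{N(P-c)}$.

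Set $A(z):=D(f^n\sigma)(z)$. A good point has a regular time in $[n,N]$. So at such a point the smallest singular value of $A$ is at least $e^{-2\Lambda N}$.

**Step 3: matching the two discs.** Consider the regularized left inverse
$$B_0:=(A^{T}A+e^{-8\Lambda N}I)^{-1}A^{T}.$$
It has norm at most $e^{4\Lambda N}$, and its Lipschitz constant is bounded in terms of $N$. At good points, $AB_0$ is within $e^{-4\Lambda N}$ of the orthogonal projection onto $\mathrm{Im}\,A$.

Cut $B_0$ off near $\partial Q$ and mollify it, at scales depending only on $N$. We get a smooth $B$ which vanishes near $\partial Q$ and has $C^r$ norm bounded in terms of $N$. We can arrange that $\|B\|\le e^{4\Lambda N}$ everywhere and $\|B-B_0\|\le e^{-5\Lambda N}$ at good points. Define
$$V:=f^n\sigma'-f^n\sigma,\qquad h:=\mathrm{id}-BV,\qquad\Delta:=f^N\sigma'h-f^N\sigma.$$
For small $\delta$, the map $h$ is a $C^r$ diffeomorphism of $Q$. We have $|V|\le e^{\Lambda N}\delta$, and Taylor's formula gives
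$$V=Df^n(\sigma)(\sigma'-\sigma)+o(\delta),\qquad f^n\sigma'h-f^n\sigma=V-ABV+o(\delta).$$

At a good point, the distance from $V$ to $\mathrm{Im}\,A$ is at most $e^{-\chi n}\delta+o(\delta)$. Hence
$$|f^n\sigma'h-f^n\sigma|\le e^{-\chi n}\delta+2e^{-3\Lambda N}\delta+o(\delta)\le2e^{-\chi n}\delta.$$
Apply $f^{N-n}$ and use the choice of $\zeta$. Together with the trivial bound at the other points, this gives
$$|\Delta|\le2e^{-\chi N/2}\delta\ \text{ at good points},\qquad|\Delta|\le e^{8\Lambda N}\delta\ \text{ everywhere}.\tag{4.4}$$

**Step 4: the matched images belong to $\mathcal W$.** The chain rule gives $D^r(f^n\sigma)=Df^n(\sigma)D^r\sigma$ plus terms involving only derivatives of $\sigma$ of order less than $r$. Therefore
$$\|V\|_{C^{r-1}}=o(1),\qquad\|D^rV\|\le2e^{\Lambda N}+o(1).$$
It follows that $\|h-\mathrm{id}\|_{C^{r-1}}=o(1)$ and $\|D^rh\|\le2e^{5\Lambda N}+o(1)$. The same argument applied to $\Delta$ gives
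$$\|\Delta\|_{C^{r-1}}=o(1),\qquad\|D^r\Delta\|\le e^{7\Lambda N}.$$
The exponent in the last bound does not depend on $r$.

Subdivide each $\theta\in\mathcal P_N(\sigma)$ into $\lesssim e^{8u\Lambda N/r}\le e^{\eta N}$ maps $\tilde\theta$, using cubes of side at most $e^{-8\Lambda N/r}$. Then $\|\Delta\tilde\theta\|_r\le e^{-\Lambda N}+o(1)\le\epsilon/2$. So both $f^N\sigma\tilde\theta$ and $f^N\sigma'h\tilde\theta$ belong to $\mathcal W$.

**Step 5: conclusion.** Set $G:=g\,e^{(S_N\phi)\sigma}$ and $G':=(g\,e^{(S_N\phi)\sigma'})h$. Changing variables by $h$, we get
$$\begin{aligned}\langle\sigma,g;\mathcal L_\phi^N\rho\rangle-\langle\sigma',g;\mathcal L_\phi^N\rho\rangle&=\sum_{\tilde\theta}\Big[\langle f^N\sigma\tilde\theta,G\tilde\theta;\rho\rangle-\langle f^N\sigma'h\tilde\theta,G\tilde\theta;\rho\rangle\Big]\\&\quad+\sum_{\tilde\theta}\langle f^N\sigma'h\tilde\theta,(G-G')\tilde\theta;\rho\rangle.\end{aligned}$$

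We have $\|G-G'\|_\infty\le C_N\delta^\gamma$ and $\|G-G'\|_{C^\gamma}\le C_N$. By (4.2), the second sum is at most $C_N\delta^{\gamma/2}|\rho|_1=o(\delta^\beta)|\rho|_1$.

In the first sum, $\|G\tilde\theta\|_{C^\gamma}\lesssim w(\theta)$. By (2.2), Step 2 and (4.4), this sum is
$$\lesssim e^{\eta N}\Big(e^{N(P+2\eta)}e^{-\beta\chi N/2}+e^{N(P-c)}e^{8\beta\Lambda N}\Big)\delta^\beta|\rho|_2.$$
By the choice of $\beta$ and $\eta$, both exponential rates here and both rates in (4.3) are smaller than $P$. The proposition follows. ∎

### 4.3. Proof of Theorem 1.1

By Lemma 4.2, Proposition 4.3 and Hennion's theorem [Hen93], the essential spectral radius of $\mathcal L_\phi$ is at most $\kappa$. Fix $\kappa'$ with $\max(\kappa,e^{P-c_0/4})<\kappa'<e^P$ such that the circle of radius $\kappa'$ avoids the spectrum. For $\psi$ close to $\phi$ in $C^\gamma(M,\mathbb C)$, the spectrum of $\mathcal L_\psi$ outside this circle consists of finitely many eigenvalues, with constant total multiplicity [Kat66].

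**Proposition 4.4.** *Let $\psi$ be close to $\phi$, and let $R_\psi$ be the spectral radius of $\mathcal L_\psi$.*

(i) *We have $R_\psi\le e^{P(\mathrm{Re}\,\psi)}$.*

(ii) *Suppose that $\psi$ is real. Let $\nu$ be an ergodic measure with at most $u$ non-negative exponents and $\mathrm{Ent}_f(\nu)+\langle\nu,\psi\rangle>\log\kappa'$. Then $\log R_\psi\ge\mathrm{Ent}_f(\nu)+\langle\nu,\psi\rangle$, and $R_\psi$ is an eigenvalue.*

*Proof.* (i) Let $\lambda$ be an eigenvalue with $|\lambda|>\kappa'$. It is a pole of $z\mapsto\langle\sigma,g;(z-\mathcal L_\psi)^{-1}\rho\rangle$, with non-zero residue, for some $\sigma$, $g$ and $\rho\in\mathcal D$. The residue is continuous in $\sigma$ for the uniform topology. So we can take $\sigma$ of class $C^\infty$.

Apply Proposition 2.3 to $\mathrm{Re}\,\psi$ and to a subdivision of $\sigma$, with an arbitrary $\eta'>0$ in place of $\eta$. By (4.1) and (2.2),
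$$|\langle\sigma,g;\mathcal L_\psi^n\rho\rangle|\lesssim e^{n(P(\mathrm{Re}\,\psi)+2\eta')}.$$
Hence $|\lambda|\le e^{P(\mathrm{Re}\,\psi)}$. Since $\kappa'<e^{P(\mathrm{Re}\,\psi)}$, this proves (i).

(ii) We compute the weights with $\psi$. Fix $m$ as in (2.4). For $\psi$ close to $\phi$, that estimate holds with $c_0/4$ in place of $c_0/2$. Let $Y_l$ be the total weight of $\mathcal P_{lm}(\sigma)$, and $Y'_l$ the weight of the pieces with $\max|J(f^{lm}\sigma\theta)|>\delta_m$. Then
$$Y_{l+1}\le C\,Y_l'+e^{m(P-c_0/4)}Y_l.$$

The function $|J(f^{lm}\sigma\theta)|$ is uniformly Lipschitz. So its integral is bounded from below for the pieces counted in $Y_l'$. With $\rho_0(x,\xi):=|\xi|$, we deduce from (2.1) and (4.1) that
$$Y_l'\lesssim\langle\sigma,1;\mathcal L_\psi^{lm}\rho_0\rangle\lesssim\|\mathcal L_\psi^{lm}\|.$$
Proposition 2.3(iii) now gives $P_u(\psi)\le\max(\log R_\psi,\,P-c_0/4)$. The desired inequality follows from Lemma 2.2.

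In particular $R_\psi>\kappa'$. So some series $\sum z^n\langle\sigma,g;\mathcal L_\psi^n\rho\rangle$ with $\rho\in\mathcal D$ has radius of convergence $1/R_\psi$. By linearity we can assume that $g$ and $\rho$ are non-negative. The coefficients are then non-negative, and by Pringsheim's theorem the series is singular at $1/R_\psi$. Hence $R_\psi$ is an eigenvalue. ∎

Applying this to $\psi=\phi$ and to an ergodic equilibrium state completes the proof of Theorem 1.1.

## 5. Statistical properties of equilibrium states

We subtract a constant from $\phi$ so that $P=0$, and write $\mathcal L:=\mathcal L_\phi$. Let $\Pi$ be the spectral projection for the eigenvalue $1$ and $s$ its rank. On $\Pi\mathcal B$ the operator $\mathcal L$ is unipotent, so $\mathcal L^{-n}\Pi$ is defined and polynomial in $n$. We identify a function with the operator of multiplication by it. Thus
$$\mathcal L^n\,\Psi=(\Psi\circ f^n)\,\mathcal L^n.\tag{5.1}$$

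### 5.1. Finiteness

**Proposition 5.1.** *The formula $\langle\mu,\psi\rangle:=s^{-1}\mathrm{Tr}(\psi\mathcal L\Pi)$ defines an equilibrium state $\mu$. Every ergodic equilibrium state $\nu$ satisfies $\nu\le s\mu$. In particular, there are at most $s$ of them.*

*Proof.* Let $\psi$ be real and $\gamma$-Hölder. For small $t\in\mathbb C$, let $\lambda_1(t),\dots,\lambda_s(t)$ be the eigenvalues of $\mathcal L_{\phi+t\psi}$ near $1$. They are given by Puiseux series [Kat66]. By Proposition 4.4(i),
$$\mathrm{Re}\log\lambda_i(t)\le P\big(\phi+(\mathrm{Re}\,t)\psi\big)\le|t|\,\|\psi\|_\infty.\tag{5.2}$$

The leading term of $\log\lambda_i(t)$ cannot be $bt^a$ with $b\neq0$ and $a<1$. Indeed, such a term takes all arguments when $t$ turns around $0$, which contradicts (5.2). So $\log\lambda_i(t)=a_it+o(t)$.

Taking $t$ imaginary in (5.2) shows that $a_i$ is real. Taking $t$ real and using the convexity of the pressure gives
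$$\min\psi\le a_i\le P(\phi+\psi)\le\max\psi.$$
First order perturbation theory gives $\sum a_i=\mathrm{Tr}(\psi\mathcal L\Pi)$. Hence $\mu$ extends to a probability measure with $\langle\mu,\psi\rangle\le P(\phi+\psi)-P(\phi)$ for all continuous $\psi$. As the entropy is upper semi-continuous, $\mu$ is an equilibrium state [Wal82, Theorem 9.15].

Let $\nu$ be an ergodic equilibrium state and $t>0$ small. By Proposition 4.4, the spectral radius of $\mathcal L_{\phi+t\psi}$ is an eigenvalue close to $1$, and it is at least $e^{t\langle\nu,\psi\rangle}$. So $\max a_i\ge\langle\nu,\psi\rangle$.

If $\psi\ge0$, all the $a_i$ are non-negative, and therefore $s\langle\mu,\psi\rangle\ge\langle\nu,\psi\rangle$. This proves that $\nu\le s\mu$. Distinct ergodic measures are mutually singular, so any finite sum of distinct ergodic equilibrium states is also bounded by $s\mu$. Comparing masses gives the last assertion. ∎

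### 5.2. Decay of correlations

By Theorem 1.1, there is $\vartheta<1$ such that
$$\mathcal L^n=\sum_\lambda\lambda^np_\lambda(n)+O(\vartheta^n).\tag{5.3}$$
Here $\lambda$ runs over the finitely many eigenvalues of modulus $1$, and the $p_\lambda$ are polynomials whose coefficients have finite rank. We will use that a scalar sequence $\sum\lambda^nq_\lambda(n)$, with distinct $\lambda$ of modulus $1$ and polynomials $q_\lambda$, is bounded only if all the $q_\lambda$ are constant.

**Lemma 5.2.** *For each ergodic equilibrium state $\nu$, there is a bounded operator $T$ with range in $\Pi\mathcal B$ such that $\langle\nu,\Psi\rangle=\mathrm{Tr}(\Psi T)$ for all $\gamma$-Hölder $\Psi$.*

*Proof.* By Proposition 5.1, $\mu$ is a combination with positive coefficients of the finitely many ergodic equilibrium states. These are linearly independent. By the ergodic theorem, we can therefore choose a Hölder function $g$ such that $s\langle\mu,g\,(\Psi\circ f^n)\rangle$ converges to $\langle\nu,\Psi\rangle$ in Cesàro mean, for all $\Psi$.

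By (5.1) and the cyclicity of the trace,
$$s\langle\mu,g\,(\Psi\circ f^n)\rangle=\mathrm{Tr}(g\,\mathcal L^n\Psi\mathcal L^{1-n}\Pi)=\mathrm{Tr}(\Psi T_n),\qquad T_n:=\mathcal L^{1-n}\Pi\,g\,\mathcal L^n.$$
By (5.3), $T_n=\sum\lambda^nT_\lambda(n)+o(1)$, where the $T_\lambda$ are polynomials whose values have range in $\Pi\mathcal B$. The left-hand side above is bounded in $n$. So its Cesàro limit is $\mathrm{Tr}(\Psi\,T_1(0))$, and we take $T:=T_1(0)$. ∎

**Proposition 5.3.** *Let $\nu$ be an ergodic equilibrium state. For $\gamma$-Hölder functions $\Psi_1,\Psi_2$ and integers $a,b\ge0$, there are constants $c_\lambda$ such that, for all $n\ge0$,*
$$\Big|\langle\nu,\Psi_1\,(\Psi_2\circ f^{a+n})\rangle-\sum_\lambda c_\lambda\lambda^n\Big|\le C(1+a+b+n)^s\,\vartheta^n\,\|\Psi_1\mathcal L^a\|\,\|\Psi_2\mathcal L^b\|,$$
*with $C$ independent of $\Psi_1,\Psi_2,a,b,n$. If $\nu$ is weakly mixing, the sum over $\lambda$ equals $\langle\nu,\Psi_1\rangle\langle\nu,\Psi_2\rangle$.*

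*Proof.* By Lemma 5.2 and (5.1), the correlation is equal to
$$\mathrm{Tr}\big((\Psi_1\mathcal L^a)\,\mathcal L^n\,(\Psi_2\mathcal L^b)\,\mathcal L^{-(a+b+n)}T\big).$$
Insert (5.3). The remainder gives the stated error, since the operator inside the trace has rank at most $s$. The main term has the form $\sum\lambda^nq_\lambda(n)$. It is bounded in $n$, so the $q_\lambda$ are constant.

If $\nu$ is weakly mixing, the correlation converges to the product along a set of density one. This forces the trigonometric sum to be equal to the product. ∎

### 5.3. Proof of Theorem 1.2

Let $\nu$ be an ergodic equilibrium state. By Proposition 5.3 and the density of Hölder functions in $L^2(\nu)$, every eigenvalue of the Koopman operator is one of the $\lambda$ in (5.3). These eigenvalues therefore form a finite group, of some order $q$. So $\nu$ is the average of $q$ cyclically permuted measures, each weakly mixing for $f^q$.

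The pair $(f^q,S_q\phi)$ satisfies (A1) and (A2), since pressures and exponents are multiplied by $q$. The $q$ measures are ergodic equilibrium states for it. Replacing $(f,\phi)$ by this pair, we can assume that $\nu$ is weakly mixing.

*Exponential mixing.* Cut the product at the largest gap $n=n_{j+1}-n_j$. Apply Proposition 5.3 with
$$\Psi_1=\prod_{i\le j}g_i\circ f^{n_i},\quad a=n_j,\qquad\Psi_2=\prod_{i>j}g_i\circ f^{n_i-n_{j+1}},\quad b=n_l-n_{j+1}.$$
By (5.1), $\Psi_1\mathcal L^a=g_0\mathcal L^{n_1}g_1\cdots\mathcal L^{n_j-n_{j-1}}g_j$, and similarly for $\Psi_2\mathcal L^b$. By (5.3), the norms of these operators are bounded by a polynomial in $n$ times the product of the Hölder norms. Induction on $l$ gives assertion 1, after slightly increasing $\vartheta$.

*Invariance principle.* Decreasing $\gamma$ if necessary, let $g$ be a real $\gamma$-Hölder observable. For small real $t$, the spectral radius of $\mathcal L_{\phi+itg}$ is at most $1$, by Proposition 4.4(i). The part of this operator outside the circle of radius $\kappa'$ has bounded norm and constant finite rank, and the resolvent is uniformly bounded on that circle. Hence, uniformly in $t$,
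$$\|\mathcal L_{\phi+itg}^n\|\le C(1+n)^C.\tag{5.4}$$

We use Gouëzel's criterion [Gou10, Theorem 1.2]. Consider $J$ blocks of times, of lengths at most $L$, which are consecutive except for one gap of length $n$. Attach a small real frequency $t_j$ to each block. Let $X_1$ and $X_2$ be the products of $\exp\big(it_j\sum_{p\in\text{block }j}g\circ f^p\big)$ over the blocks before and after the gap. For a bounded stationary process, the invariance principle with the stated error holds as soon as
$$|\langle\nu,X_1X_2\rangle-\langle\nu,X_1\rangle\langle\nu,X_2\rangle|\le C(1+L)^{CJ}e^{-n/C}.$$
Apply Proposition 5.3, with $a$ and $b$ the total lengths of the two groups of blocks. The operators $\Psi_1\mathcal L^a$ and $\Psi_2\mathcal L^b$ are products of one power of $\mathcal L_{\phi+it_jg}$ for each block. So (5.4) gives the required estimate, and assertion 2 follows.

*Pressure.* Fix $t_0$ in the interval, and use the space $\mathcal B$ built for $\phi+t_0\psi$, with a Hölder exponent common to $\phi$ and $\psi$. For $t$ close to $t_0$, apply Proposition 4.4 to an ergodic equilibrium state of $\phi+t\psi$. It shows that $e^{P(\phi+t\psi)}$ is the spectral radius of $\mathcal L_{\phi+t\psi}$, and is an eigenvalue.

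This continuous function of $t$ thus takes its values among finitely many Puiseux branches at $t_0$. On each side of $t_0$ these branches are analytic, and any two of them are either identical or nowhere equal. So the pressure is analytic on a punctured neighbourhood of $t_0$. ∎

### 5.4. Proof of Corollary 1.3

We have $P_j(\phi)\le H_j(f)+\max\phi$ and $P(\phi)\ge h+\min\phi$. So (A1) holds in case (a), and also in case (b) with $u=k$. In case (b), (A2) is automatic.

In case (a), every equilibrium state has entropy at least $h-\Omega(\phi)>H_{k-u-1}(f^{-1})$. The entropy of an ergodic measure of a smooth diffeomorphism is carried by its local unstable manifolds [LY85]. So it is at most $H_j$ if the measure has $j$ positive exponents; see also [Buz09]. Applied to $f^{-1}$, this shows that an ergodic equilibrium state has at least $k-u$ negative exponents. This is (A2).

In case (c), take $u=1$. Then (A1) holds, and every equilibrium state has entropy larger than $\log d$. By the folding version of Ruelle's inequality [LW18], the entropy is at most the folding entropy minus the sum of the negative exponents. The folding entropy is at most $\log d$. So there is a negative exponent, and (A2) holds.

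In case (d), it is enough by (b) to prove that $H_{k-1}(f)\le(k-1)\log d$. Let $\sigma$ be a $(k-1)$-disc with $\|\sigma\|_r\le1$. After subdivision into $O(e^{2(k-1)\Lambda n/r})$ cubes, it is within $e^{-2\Lambda n}$ of polynomial maps of degree less than $r$ with values in affine charts. The image of such a map lies in a complex subvariety of dimension at most $k-1$, whose degree is bounded in terms of $r$. By Gromov's volume argument [Gro03], this subvariety contains $O(d^{(k-1)n})$ points which are $(n,\epsilon)$-separated. Letting $r\to\infty$ gives the result. ∎

## References

[ALP24] E. Araujo, Y. Lima, M. Poletti, *Symbolic dynamics for nonuniformly hyperbolic maps with singularities in high dimension*, Mem. Amer. Math. Soc. 301 (2024).

[BCS22] J. Buzzi, S. Crovisier, O. Sarig, *Measures of maximal entropy for surface diffeomorphisms*, Ann. of Math. 195 (2022).

[BCS25] J. Buzzi, S. Crovisier, O. Sarig, *Strong positive recurrence and exponential mixing for diffeomorphisms*, arXiv:2501.07455.

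[BD24] F. Bianchi, T.-C. Dinh, *Equilibrium states of endomorphisms of $\mathbb P^k$: spectral stability and limit theorems*, Geom. Funct. Anal. 34 (2024).

[BOB25] S. Ben Ovadia, D. Burguet, *Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms*, preprint (2025).

[Bur24] D. Burguet, *SRB measures for $C^\infty$ surface diffeomorphisms*, Invent. Math. 235 (2024).

[Buz09] J. Buzzi, *Dimensional entropies and semi-uniform hyperbolicity*, in New Trends in Mathematical Physics, Springer, 2009.

[DL08] M. Demers, C. Liverani, *Stability of statistical properties in two-dimensional piecewise hyperbolic maps*, Trans. Amer. Math. Soc. 360 (2008).

[GL08] S. Gouëzel, C. Liverani, *Compact locally maximal hyperbolic sets for smooth maps: fine statistical properties*, J. Differential Geom. 79 (2008).

[Gou10] S. Gouëzel, *Almost sure invariance principle for dynamical systems by spectral methods*, Ann. Probab. 38 (2010).

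[Gro87] M. Gromov, *Entropy, homology and semialgebraic geometry*, Astérisque 145–146 (1987).

[Gro03] M. Gromov, *On the entropy of holomorphic maps*, Enseign. Math. 49 (2003).

[Hen93] H. Hennion, *Sur un théorème spectral et son application aux noyaux lipchitziens*, Proc. Amer. Math. Soc. 118 (1993).

[Kat66] T. Kato, *Perturbation theory for linear operators*, Springer, 1966.

[KPV19] B. Kocel-Cynk, W. Pawłucki, A. Valette, *$C^p$-parametrization in o-minimal structures*, Canad. Math. Bull. 62 (2019).

[Li26] K. Li, *Thermodynamic formalism for partially hyperbolic endomorphisms with critical set*, arXiv:2610.34068.

[LW18] G. Liao, S. Wang, *Ruelle inequality of folding type for $C^{1+\alpha}$ maps*, Math. Z. 290 (2018).

[LY85] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I, II*, Ann. of Math. 122 (1985).

[LY26] C. Luo, D. Yang, *Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms*, arXiv:2602.04275.

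[New89] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[RS80] D. Ruelle, M. Shub, *Stable manifolds for maps*, Lecture Notes in Math. 819, Springer, 1980.

[Wal82] P. Walters, *An introduction to ergodic theory*, Springer, 1982.

[Yom83] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983).

[Yom87] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).
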